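\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gb}{\overline{\Gamma}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Picard-Fuchs Uniformization in Every Dimension]{Picard-Fuchs Uniformization in Every Dimension: Modularity and Analytic Continuation of the Mirror Map}
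\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doran characterized the families of elliptic curves and lattice polarized K3 surfaces whose mirror maps are automorphic functions \cite{Dor1,Dor2}. We do the same for Calabi-Yau families of any dimension with any number of parameters. The mirror map is automorphic if and only if it continues meromorphically to the unit polydisc. This happens exactly when there are no instanton corrections and the period mapping identifies the base birationally with an arithmetic quotient of a tube domain. We also show that instanton corrections which converge on the unit polydisc must vanish.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The {\em mirror map} $z(q)$ of a family of Calabi-Yau manifolds is a local inverse to a ratio of periods. Lian and Yau observed that for many K3 pencils it is a Hauptmodul \cite{LY}. Doran explained this in \cite{Dor1}. His main theorem decides, for a family of $M_n$-polarized K3 surfaces over $\PP^1$, whether the mirror map is modular. The criterion is a condition on the ramification of the {\em generalized functional invariant}, the map from the base to the modular curve of $\Gamma_0(n)^*$.

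In \cite{Dor2} Doran extended the criterion to other families with surjective period mappings. For one-parameter families of threefolds he expressed automorphicity by a differential equation involving the Yukawa coupling. Certain hypergeometric mirror maps are known not to be modular: see Zudilin \cite{Zud}, and the bounds of Krattenthaler and Rivoal on their radii of convergence \cite{KR}. In general the difficulty is that, from dimension three on, the monodromy group need not act on the period ratio, and there is no modular variety with which to compare the base.

Here we treat every algebraic family with a point of maximal unipotent monodromy. The dimension $d$ of the fibers and the number $r$ of parameters are arbitrary, and nothing is assumed about the other singular fibers or the coefficients of $z(q)$. The main result, Theorem \ref{thmod}, is this:
\begin{quotation}
The mirror map is automorphic if and only if it continues meromorphically to the polydisc $|q_1|,\dots,|q_r|<1$. This holds if and only if there are no instanton corrections and the generalized functional invariant, which then exists, is birational.
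\end{quotation}
Doran also asked when the mirror map is {\em commensurable} with a Thompson series. Theorem \ref{thcomm} answers the corresponding question for arbitrary automorphic functions:
\begin{quotation}
The mirror map is algebraic over a field of automorphic functions if and only if the instanton corrections continue meromorphically to the unit polydisc, and this holds if and only if they vanish.
\end{quotation}

The definitions are collected in \S\ref{secdef}. There we also show that a monodromy transformation which fixes the canonical coordinates fixes the vanishing cycle up to sign.

The analytic tool, proved in \S\ref{secschwarz}, is a Schwarz lemma at a maximally unipotent point. A disc on which the vanishing cycle is single-valued has radius at most one in the canonical normalization, and radius one forces the period point to follow a nilpotent orbit. Sharp Schwarz inequalities for variations of Hodge structure defined on a whole disc were obtained by Hu, L\"u and Zuo \cite[\S4]{HLZ}. Our discs may meet singular fibers, possibly infinitely often. We therefore work only with the Hodge components of one flat section, as Griffiths and Schmid do in the theorem of the fixed part \cite[\S7]{Sch}.

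In \S\ref{sectube} we study families without instanton corrections. Their period points lie in a symmetric tube domain. This is essentially known from work of Gross \cite{Gro} and Friedman-Laza \cite{FL} (see also \cite{LiuY}), and we prove the form we need. The mirror map is then an algebraic function on an arithmetic quotient. For $r>1$ the polydisc need not correspond to the whole tube domain, and we use Ratner's orbit closure theorem to show that it nevertheless detects all ramification.

The two main theorems are proved in \S\ref{secmain}. Finally, \S\ref{secapp} recovers Doran's criterion, extends Picard-Fuchs uniformization to all dimensions, and shows that the instanton numbers of a threefold family either vanish or grow exponentially along a subsequence.

We use freely the theory of degenerating Hodge structures \cite{Sch,CKS}.

\section{Calabi-Yau variations and their mirror maps}\label{secdef}

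\subsection{Period mappings}

Let $S$ be a smooth connected quasi-projective variety of dimension $r\ge1$, with a smooth projective compactification $\overline S$.

\begin{definition}
A polarized variation of Hodge structure of weight $d\geq 1$ is of {\em Calabi-Yau type} if its Hodge types are among the $(k,d-k)$ with $0\le k\le d$, and $h^{d,0}=1$.
\end{definition}

\begin{example}
The primitive middle cohomology of a smooth projective family of Calabi-Yau $d$-folds is an integral variation of Calabi-Yau type.
\end{example}

Fix an integral variation of Calabi-Yau type on $S$. Let $V$ be its space of complex flat sections on the universal cover $\widetilde S$, let $Q$ be the polarization, and let $\Gamma$ be the monodromy group. For $s\in\widetilde S$ write $\Phi(s)$ for the Hodge filtration and $\omega(s)\in\PP(V)$ for the {\em period point}, the line $F^d$.

\subsection{Canonical coordinates and instanton corrections}

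\begin{definition}[Morrison \cite{Mor}]
Let $P\in\overline S$ be a point near which $S=\{z_1\cdots z_r\ne0\}$ in local coordinates, with unipotent local monodromies $e^{N_1},\dots,e^{N_r}$. Let $W$ be the weight filtration of $N=\sum N_j$, centered at $d$. Then $P$ is a {\em point of maximal unipotent monodromy} if $\dim W_0=1$ and $(N_1,\dots,N_r):W_2/W_0\to W_0^{\oplus r}$ is an isomorphism.
\end{definition}

Fix such a point. Choose a rational basis $\gamma_0,\dots,\gamma_r$ of $W_2$ with $\gamma_0\in W_0$ and $N_i\gamma_j=-\delta_{ij}\gamma_0$. We call $\gamma_0$ the vanishing cycle. Put
\[
\ell_j=Q(\cdot,\gamma_j),\qquad \cT=(\ell_1/\ell_0,\dots,\ell_r/\ell_0):\PP(V)\dashrightarrow\C^r .
\]
Write $N(a)=\sum a_jN_j$ and $\one=(1,\dots,1)$. Then $\cT\circ e^{N(a)}=\cT+a$.

Let $\tau=\cT\circ\omega$ and $q_j=e^{2\pi i\tau_j}$. The limiting Hodge line $F^d$ at $P$ maps onto $\mathrm{Gr}^W_{2d}$, so $\ell_0$ does not vanish on it. By the nilpotent orbit theorem each $q_j/z_j$ is therefore a unit at $P$, and the $q_j$ are local coordinates. Another choice of the $\gamma_j$ multiplies them by roots of unity, so the unit polydisc is well defined.

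\begin{definition}
The {\em mirror map} is the inverse $z:(\C^r,0)\to(\overline S,P)$ of the chart $q$. We regard it as a function of $q$ or of $\tau$.
\end{definition}

\subsection{The monodromy group}

Let $G$ be the identity component of the Zariski closure of $\Gamma$, with complex Lie algebra $\g$. It contains the $e^{N(a)}$. Let $H_s$ act by $k-d/2$ on the part of type $(k,d-k)$ at $s$. By theorems of Deligne and Andr\'e, $G$ is semisimple and every $H_s$ normalizes $\g$ \cite[\S4.2]{Del2}, \cite{And1}.

\begin{lemma}\label{lemirr}
The span $V'$ of the lines $\omega(s)$ is a rational subvariation. It is irreducible under $G$ and contains $W_2$.
\end{lemma}
\begin{proof}
Each $H_s$ preserves the isotypic components of $V$ under $G$. So $\omega(s)$ lies in one of them, by continuity the same one for all $s$. This component contains the limiting line $F^d$, which $N^d$ maps onto $W_0$. As $N^d$ has rank one, the component is irreducible. It is spanned by $G\gamma_0$, hence rational, and it equals $V'$ because $V'$ is $\Gamma$-stable. Finally, the $N_j$ map $W_2\cap V'^\perp$ into $W_0\cap V'^\perp=0$, so $W_2\cap V'^\perp=0$.
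\end{proof}

{\em From now on we replace $V$ by $V'$.} This is the part of the variation seen by the Picard-Fuchs equations, and it has the same mirror map. By the nilpotent orbit theorem,
\[
\Phi(\tau)=e^{N(\tau)}\Psi(q),\qquad \omega(\tau)=e^{N(\tau)}\psi(q),
\]
with $\Psi$ and $\psi$ holomorphic at $q=0$. We put $\omega_\infty=\psi(0)$ and note that $\cT(\psi(q))=0$.

\begin{definition}
There are {\em no instanton corrections} if $\Psi$ is constant.
\end{definition}

\begin{example}\label{egthree}
Let $d=3$ and $r=h^{2,1}$. The periods are governed by a prepotential, the sum of a cubic polynomial in $\tau$ and a series
\[
I(q)=(2\pi i)^{-3}\sum_{\beta\ne0}n_\beta\,\mathrm{Li}_3(q^\beta).
\]
The $n_\beta$ are the {\em instanton numbers}. The flag $\Psi(q)$ is given by polynomials in $I$ and its $\tau$-derivatives, and it is constant exactly when $I=0$ \cite[Ch.~8]{CK}.
\end{example}

Since $H_s$ is traceless and normalizes $\g$, Schur's lemma gives $H_s\in\g$. The homomorphisms $e^{i\phi}\mapsto\exp(2i\phi H_s)$ from the circle to $G(\R)$ vary continuously, so they are conjugate under the identity component $G(\R)^+$. Thus all the $\Phi(s)$ lie in one $G(\R)^+$-orbit, inside a flag variety $\cF$ of $G$. The image $X$ of $\cF$ in $\PP(V)$ is the unique closed $G$-orbit, so it is defined over $\R$. The image under $\omega$ of any nonempty open subset of $\widetilde S$ is Zariski dense in $X$, because its closure is $\Gamma$-stable. We regard $\cT$ as a rational map on $X$.

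\begin{lemma}\label{lempole}
The union of the polar divisors of the components of $\cT$ is $X\cap\{\ell_0=0\}$. If $g\in\Gamma$ and $\cT\circ g=\cT$ on $X$, then $g\gamma_0=\pm\gamma_0$.
\end{lemma}
\begin{proof}
Choose an $\mathfrak{sl}_2$-triple $(N,Y,N^+)$ in $\g$ with $[Y,N]=-2N$, and grade $\g$ by $\operatorname{ad}Y$. The subspace $\g_{\le2}$ contains $N^+$ and all lowest weight vectors, so it generates $\g$. It maps $\gamma_0$ into $W_2$.

Suppose that no $\ell_j/\ell_0$ has a pole along some component $C$ of $X\cap\{\ell_0=0\}$. For $\xi\in\g_{\le2}$, the logarithmic derivative $(\ell_0\circ\xi)/\ell_0$ of $\ell_0$ along $\xi$ then has no pole on $C$. This means that the vector field $\xi$ is tangent to $C$. Hence $C$ is $G$-stable, which is impossible.

If $\cT\circ g=\cT$, it follows that $(\ell_0\circ g)/\ell_0$ is a unit on $X\cap\{\ell_0\ne0\}$. The line $\C\ell_0$ is fixed by the parabolic subalgebra $\g_{\le0}$, so this open set contains an open Bruhat cell, which is an affine space. The unit is therefore constant. As $X$ spans $V$, the rational vector $\gamma_0$ is an eigenvector of $g$. Since $g$ preserves a lattice, the eigenvalue is $\pm1$.
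\end{proof}

\section{A Schwarz lemma at a maximally unipotent point}\label{secschwarz}

This section is local and has its own notation. Let $E$ be a closed discrete subset of the disc $|w|<R$, with $0\notin E$. Consider a {\em real} variation of Calabi-Yau type on the complement of $E\cup\{0\}$, with quasi-unipotent local monodromies. Suppose that the monodromy at $0$ is $e^N$, with $N$ nilpotent and $N^d\ne0$. Then $W_0$ is a line, and we choose a real generator $\gamma$.

Write $w=e^{2\pi it}$ and $t=x+iy$, so that $y>y_0=-(\log R)/2\pi$. Let $F_\infty=\lim e^{-tN}F(t)$ and $\omega_\infty=F^d_\infty$. We assume:
\begin{itemize}
\item[(A)] every monodromy transformation sends $\gamma$ to $\pm\gamma$;
\item[(B)] $Q(\omega_\infty,v)/Q(\omega_\infty,\gamma)$ is real for every real $v\in W_2$.
\end{itemize}

\subsection{Hodge components of the vanishing cycle}

Let $\gamma^k$ be the component of $\gamma$ of type $(k,d-k)$. Using the Hodge norm, put
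\[
f_k=\|\gamma^k\|^2,\qquad h_k=f_k-f_{k-1}+\dots+(-1)^kf_0 ,\qquad h_{-1}=0.
\]
By (A) these are single-valued functions of $w$. We have $f_k=h_{k-1}+h_k$, and $h_d=0$ because $Q(\gamma,\gamma)=0$.

Write the flat connection as $\nabla_t=\partial+\theta$ and $\nabla_{\bar t}=\bar\partial+\theta^*$. Here $\partial,\bar\partial$ form the metric connection of the Hodge bundles, and $\theta$ lowers $k$ by one and commutes with $\bar\partial$. Put $c_k=\langle\theta\gamma^{k+1},\gamma^k\rangle=\langle\gamma^{k+1},\theta^*\gamma^k\rangle$.

\begin{lemma}\label{lemsub}
For $0\le k<d$,
\[
\partial h_k=-c_k,\qquad \bar\partial\partial h_k=\|\theta\gamma^{k+1}\|^2+\|\theta^*\gamma^k\|^2 .
\]
The function $h_k$ extends subharmonically across $E$.
\end{lemma}
\begin{proof}
Flatness of $\gamma$ means that
\begin{equation}\label{eqflat}
\partial\gamma^k=-\theta\gamma^{k+1},\qquad\bar\partial\gamma^k=-\theta^*\gamma^{k-1}.
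\end{equation}
Hence $\partial f_k=-c_k-c_{k-1}$, which gives the first formula. The second follows from \eqref{eqflat} and
$\bar\partial c_k=\langle\theta\bar\partial\gamma^{k+1},\gamma^k\rangle+\langle\theta\gamma^{k+1},\partial\gamma^k\rangle$.
A flat section fixed by a power of the local monodromy has bounded Hodge norm near the puncture \cite[(6.6), (6.7)]{Sch}. So $h_k$ is bounded near each point of $E$, and the singularity is removable.
\end{proof}

\subsection{Behavior at the origin}

Condition (B) serves to exclude a term of order $1/y$ from the next estimate.

\begin{lemma}\label{lemasy}
There is $\kappa>0$ such that for $0\le k<d$, uniformly in $x$ as $y\to\infty$,
\[
y^dh_k=\kappa\tbinom{d-1}{k}+O(y^{-3/2}),\qquad \partial_y(y^dh_k)=O(y^{-5/2}).
\]
\end{lemma}
\begin{proof}
We use Deligne's splitting \cite[(2.20), (3.12)]{CKS}. There is a real infinitesimal isometry $\delta$, commuting with $N$, such that the mixed Hodge structure $(W,\hat F)$ with $\hat F=e^{-i\delta}F_\infty$ is split over $\R$. Let $Y$ act by $n-d$ on its part of weight $n$. Then $\delta=\sum_{n\ge2}\delta_n$ with $[Y,\delta_n]=-n\delta_n$, and $e^{tN}\hat F$ is an $SL_2$-orbit in the period domain.

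Let $u$ be a real generator of $\hat F^d$, the part of weight $2d$. The span $V_0$ of $u,Nu,\dots,N^du$ contains $\gamma$. It is an orthogonal summand of the $SL_2$-orbit, isomorphic to the $d$th symmetric power of the standard variation of weight one, and $\gamma$ is a multiple of a $d$th power. So at the Hodge structure $e^{iN}\hat F$ we have $f_k=\kappa\binom dk$ and $h_k=\kappa\binom{d-1}k$ for some $\kappa>0$.

For real $v\in W_2$ we have
\[
Q(e^{i\delta}u,v)=Q(u,v)+iQ(\delta_2u,v),\qquad Q(e^{i\delta}u,\gamma)=Q(u,\gamma).
\]
By (B), $\delta_2u$ lies in $W_2^\perp=W_{2d-3}$. As it has pure weight $2d-2$, it vanishes. Thus $\delta_2$ kills $V_0$ and preserves $V_0^\perp$. Consequently the value of $h_k$ at $e^{iN}e^{i\epsilon^2\delta_2}\hat F$ is independent of $\epsilon$, for small real $\epsilon$. Its value at $e^{iN}\exp(i\sum\epsilon^n\delta_n)\hat F$ is therefore a smooth function of $\epsilon$ of the form $\kappa\binom{d-1}k+O(\epsilon^3)$.

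Now write $F(t)=e^{tN}e^{\eta(w)}F_\infty$, with $\eta$ a holomorphic family of infinitesimal isometries and $\eta(0)=0$. The real isometry $y^{Y/2}e^{-xN}$ multiplies $\gamma$ by $y^{-d/2}$. Hence $y^dh_k(t)$ is the value of $h_k$ at
\[
y^{Y/2}e^{-xN}F(t)=e^{iN}\exp\bigl(\Ad(y^{Y/2})\eta(w)\bigr)\exp\Bigl(i\sum y^{-n/2}\delta_n\Bigr)\hat F .
\]
The term involving $\eta$ and its $y$-derivative decay exponentially. Taking $\epsilon=y^{-1/2}$ gives both estimates.
\end{proof}

\subsection{The radius of the disc}

\begin{theorem}\label{thschwarz}
Under {\rm(A)} and {\rm(B)} we have $R\le1$. If $R=1$, then $F^d(t)=e^{tN}\omega_\infty$ for large $y$.
\end{theorem}
\begin{proof}
Let $m_k(y)=\int_0^1h_k\,dx$, so that $m_{-1}=m_d=0$. For $0\le k<d$ the function $m_k$ is convex on $(y_0,\infty)$ by Lemma \ref{lemsub}. It is smooth outside the discrete set of heights of points of $E$. By Lemma \ref{lemasy} and convexity, it is positive and its one-sided derivatives are negative throughout.

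Away from the exceptional heights, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eqcs}
m_k'^2\le\Bigl(2\int_0^1|c_k|\,dx\Bigr)^2\le
\begin{cases}
4(m_{k-1}+m_k)\int_0^1\|\theta\gamma^{k+1}\|^2dx,\\[3pt]
4(m_k+m_{k+1})\int_0^1\|\theta^*\gamma^k\|^2dx.
\end{cases}
\end{equation}
Since $m_k''=4\int_0^1\bar\partial\partial h_k\,dx$, we obtain
\[
\frac{m_k''}{m_k'^2}\ge\frac1{m_{k-1}+m_k}+\frac1{m_k+m_{k+1}} .
\]
Consider the positive function $U=-\sum_{k=0}^{d-1}m_k/m_k'$. It satisfies
\[
U'=-d+\sum_{k=0}^{d-1}\frac{m_km_k''}{m_k'^2}\ \ge\ -d+\sum_{k=0}^{d}\frac{m_{k-1}+m_k}{m_{k-1}+m_k}=1 .
\]
At an exceptional height each $m_k'$ can only jump upward, and so can $U$. Hence $U-y$ is nondecreasing. By Lemma \ref{lemasy}, $U-y=O(y^{-1/2})$ at infinity. So $0<U\le y$, which forces $y_0\ge0$, that is, $R\le1$.

Suppose $y_0=0$. Then $U(y)-y\ge U(\epsilon)-\epsilon>-\epsilon$ for arbitrarily small $\epsilon>0$, so $U=y$. All the inequalities \eqref{eqcs} are then equalities. For large $y$, where every $f_k$ is positive, this says that $h_k$ is independent of $x$ and
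\[
\theta\gamma^{k+1}=(c_k/f_k)\gamma^k,\qquad\theta^*\gamma^k=(\bar c_k/f_{k+1})\gamma^{k+1}.
\]
These coefficients depend only on $y$ and are $O(1/y)$. By \eqref{eqflat}, the vectors $\gamma^0,\dots,\gamma^d$ form a frame $M(t)$ of a flat subspace, and $M^{-1}dM$ is invariant under real translations and is $O(1/y)$. Hence $M(t+b)=e^{bA}M(t)$ for real $b$, with $A$ a constant endomorphism of this subspace. Being conjugate to $M^{-1}\partial_xM$ for every large $y$, $A$ is nilpotent. Taking $b=1$ shows that $A$ is the restriction of $N$.

The line $F^d(t)$ is spanned by $\gamma^d$. Thus $e^{-tN}F^d(t)$ is holomorphic and independent of $x$, hence constant.
\end{proof}

\section{Uncorrected case: tube domains}\label{sectube}

We return to the notation of \S\ref{secdef}. A {\em symmetric cone} is a homogeneous self-dual open convex cone $\Omega\subset\R^r$. These are the cones whose tubes $\R^r+i\Omega$ are Hermitian symmetric domains, and the automorphisms of such a tube are birational maps of $\C^r$ \cite[Ch.~V]{Sat}, \cite[Ch.~X]{FK}.

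\subsection{Generalized functional invariant}

Let $D\subset X$ be the $G(\R)^+$-orbit containing the period points. It is preserved by $\Gamma$.

\begin{proposition}[compare \cite{FL}]\label{proptube}
The following are equivalent: $\Psi$ is constant; $\psi$ is constant; $\dim X\le r$. When they hold:
\begin{enumerate}
\item $\cT$ identifies $D$ with $\R^r+i\Omega$ for a symmetric cone $\Omega$, and $\HH^r\subset D$;
\item the image $\Gb$ of $\Gamma$ in $\Aut(D)$ is an arithmetic lattice, and the period mapping induces a dominant, generically finite morphism $\cH:S\to\Gb\backslash D$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each of the three conditions implies the next, so assume $\dim X\le r$. The map $a\mapsto e^{N(a)}\omega_\infty$ is a section of $\cT$. So $\dim X=r$ and $\cT$ is a local isomorphism at $\omega_\infty$. Since $\cT(\psi(q))=0$, the map $\psi$ is constant. The orbit $\{e^{N(a)}\omega_\infty\}$ is Zariski open in $X$, so it equals its complex conjugate. Its only point with $\cT=0$ is $\omega_\infty$, which is therefore real.

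Take $s$ where $\omega:\widetilde S\to X$ is a local isomorphism. Griffiths transversality gives $\g\,\omega(s)\subset F^{d-1}$. Choose a Cartan subalgebra containing $H_s$ and positive roots for which $H_s$ is dominant. Then $\omega(s)$ is the highest weight line. Each simple factor of $\g$ acts nontrivially, so its lowest root vector moves this line. Its highest root must therefore take the value $1$ on $H_s$. Thus $\operatorname{ad}H_s$ has exactly the eigenvalues $-1,0,1$ on every simple factor, and the nonnegative eigenspaces form a maximal parabolic subalgebra of that factor.

It follows that $\cF\to X$ is an isomorphism, so $\Psi$ is constant. Because the Weil operator gives a Cartan involution, $D$ is a Hermitian symmetric domain with compact dual $X$ \cite[1.1.17]{Del3}, and $\Aut(D)$ has Lie algebra $\g_\R$.

By the Poincar\'e-Birkhoff-Witt theorem, $F^{d-k}$ is the $k$th osculating space of $X$ at $F^d$. Hence the filtration $\Psi(0)$ is real. The limiting mixed Hodge structure is then a direct sum of real pieces of types $(k,k)$. Let $Y$ act on them by $2k-d$. Since $\g$ is a mixed Hodge substructure of $\operatorname{End}V$, the operator $Y$ normalizes $\g$, and so lies in $\g_\R$. As $\Psi(0)$ is conjugate to $\Phi(s)$, the grading by $Y$ is
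\begin{equation}\label{eqgrading}
\g=\g_{-2}\oplus\g_0\oplus\g_2 .
\end{equation}
Here $\g_0\oplus\g_2$ is the stabilizer of $\omega_\infty$, and $\g_{\pm2}$ generate $\g$. Counting dimensions, $N_1,\dots,N_r$ is a basis of $\g_{-2}$.

Let $L\subset G(\R)$ be the connected group with Lie algebra $\g_{0,\R}$. The group $\exp(\g_{-2,\R})L$ is the identity component of a real parabolic subgroup, so it is transitive on $D$ by the Iwasawa decomposition. In the coordinates $\cT$ it acts by real affine maps. Since $e^{iyN}\omega_\infty\in D$ for large $y$, we get $D=\R^r+i\Omega$ with $\Omega$ the cone $\Ad(L)N$. This cone is symmetric because $D$ is. It contains every vector with large positive coordinates, and (1) follows.

Choose a neat arithmetic subgroup $\Gamma_1\subset G(\R)^+$. A finite \'etale cover of $S$ maps to $\Gamma_1\backslash D$. This map is algebraic by Borel's theorem \cite{Bor}, and it is dominant. For a dominant morphism of smooth varieties, the image of the fundamental group has finite index. So $\Gamma$ is commensurable with $\Gamma_1$, and (2) follows.
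\end{proof}

\begin{definition}
Following Doran, we call $\cH$ the {\em generalized functional invariant}. We take as its target the quotient by the monodromy group itself.
\end{definition}

\subsection{Coverings with a section over the polydisc}

\begin{theorem}[Ratner \cite{Rat2}, and \cite{Rat1}, Theorem 1.1]\label{thratner}
Let $\Lambda$ be a lattice in a connected Lie group $\mathsf G$, and let $\mathsf H$ be a connected subgroup generated by $\Ad$-unipotent one-parameter subgroups. There is a countable set of closed connected subgroups of $\mathsf G$ such that, for every $g\in\mathsf G$, the closure of $\Lambda g\mathsf H$ is $\Lambda\mathsf Rg$ for some $\mathsf R\supset g\mathsf Hg^{-1}$ in this set.
\end{theorem}

\begin{proposition}\label{propcover}
Suppose there are no instanton corrections. Let $B\subsetneq D$ be a $\Gb$-invariant closed analytic subset. Let $\rho:D^\sharp\to D\setminus B$ be a connected finite covering to which the action of $\Gb$ lifts. If $\rho$ has a continuous section over $\HH^r\setminus B$, then $\rho$ has degree one.
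\end{proposition}
\begin{proof}
All Lie algebras in this proof are real. Let $\mathsf G$ be the identity component of $\Aut(D)$ and $\Lambda=\Gb\cap\mathsf G$. Complete $N$ and the element $Y$ defining \eqref{eqgrading} to an $\mathfrak{sl}_2$-triple $(N,Y,N^+)$. Let $\mathfrak h$ be its span and $\mathsf H\subset\mathsf G$ the corresponding group. The $\mathsf H$-orbit of $o=i\one$ is the disc $\{t\one:t\in\HH\}$. Put $\Delta_g=g\mathsf Ho$, and call $g$ {\em generic} if $\Lambda g\mathsf H$ is dense in $\mathsf G$.

{\em Step 1: the nongeneric elements have codimension at least two.} By Theorem \ref{thratner} they lie in countably many sets
\[
Z_{\mathfrak r}=\{g:\Ad(g)\mathfrak h\subset\mathfrak r\},\qquad\mathfrak r\subsetneq\g\ \text{ a subalgebra}.
\]
Let $g\in Z_{\mathfrak r}$. In the $\mathfrak h$-module $\g/\Ad(g^{-1})\mathfrak r$ the weights $2$ and $-2$ have equal multiplicity, which is nonzero because $\g_{\pm2}$ generate $\g$. So the map $g\mapsto\Ad(g)Y\bmod\mathfrak r$, which vanishes on $Z_{\mathfrak r}$, has rank at least two there. Thus $Z_{\mathfrak r}$ lies locally in a submanifold of real codimension two.

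{\em Step 2: some generic $g$ has $\Delta_g\subset\HH^r$ and $go\notin B$.} Elements of $\exp(\g_{-2})L$ near the identity satisfy $\Delta_g\subset\HH^r$. This connected group is not contained in any $Z_{\mathfrak r}$, since otherwise $\mathfrak r$ would contain $[\g_0,N]+[\g_0,N^+]=\g_{-2}+\g_2$. It is also transitive on $D$. We need only avoid countably many proper real analytic subsets of it, which Baire's theorem allows.

{\em Step 3: $\rho$ is trivial over every $\Delta_g\setminus B$.} Let $\mu(g)$ be the order of the monodromy group of $\rho$ over the connected surface $\Delta_g\setminus B$, with $\mu(g)=0$ if $\Delta_g\subset B$. Loops avoiding $B$ persist under small changes of $g$, so $\mu$ is lower semicontinuous. It is bounded, and constant on each set $\Lambda g\mathsf H$. Hence it takes its maximal value on an open set containing all generic elements.

Let $O$ be the set of pairs $(g,p)\in\mathsf G\times D^\sharp$ with $\rho(p)=go$ and $\mu(g)$ maximal. Without the last condition these pairs form a connected manifold, because $D^\sharp$ and the stabilizer of $o$ are connected. By Step 1, the last condition removes a closed subset of a countable union of submanifolds of codimension two. So $O$ is connected.

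On $O$, the monodromy group over $\Delta_g\setminus B$ is locally constant as a group of permutations of $\rho^{-1}(go)$: it can only grow under perturbation, and its order is maximal. The pairs for which it fixes $p$ thus form an open and closed subset of $O$. This subset is nonempty by Step 2 and the hypothesis. Hence it is all of $O$, and $\mu\le1$ everywhere.

{\em Step 4.} Let $b$ be a smooth point of $B$ at which $B$ has codimension one. Since $N$ has a nonzero component in every simple factor of $\g$, the tangent lines of the discs $\Delta_g$ through $b$ span $T_bD$. One of these discs is therefore transverse to $B$. By Step 3, a small loop around $B$ at $b$ has trivial monodromy. As $D$ is simply connected, such loops normally generate $\pi_1(D\setminus B)$. So the connected covering $\rho$ is trivial.
\end{proof}

\section{General case: commensurability and modularity}\label{secmain}

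\subsection{Automorphic mirror maps}

We allow any lattice and any rescaling of the $q_j$. Let $D_1=c+\R^r+i\Omega_1$, where $c\in\C^r$ and $\Omega_1$ is a symmetric cone meeting the open positive orthant. For a lattice $\Lambda_1\subset\Aut(D_1)$ the quotient $\Lambda_1\backslash D_1$ is quasi-projective. This is classical for Fuchsian groups, and follows in general from \cite{BB} and Margulis's arithmeticity theorem. An {\em automorphic function} is a rational function on this quotient, viewed on $D_1$.

\begin{definition}\label{defaut}
The mirror map is {\em automorphic} if, for some $D_1$ and $\Lambda_1$, every function $f(z(\tau))$ with $f\in\C(S)$ agrees with an automorphic function on the part of $D_1$ where all $\im\tau_j$ are large. It is {\em commensurable} if all these functions are algebraic there over the field of automorphic functions.
\end{definition}

\begin{lemma}\label{lemcomm}
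If the mirror map is commensurable, then there are no instanton corrections, and $D_1=D$.
\end{lemma}
\begin{proof}
The Zariski closure of the set of points $(z(\tau),\Lambda_1\tau)$ in $S\times(\Lambda_1\backslash D_1)$ is irreducible of dimension $r$ and dominates both factors. Choose a dense open subset $Z$ of it which is finite \'etale over an open subset of $\Lambda_1\backslash D_1$, above which $\Lambda_1$ acts freely. The universal cover $\widetilde Z$ then has a map $\lambda$ onto a dense open subset of $D_1$. For suitable lifts, $\lambda=\cT\circ\omega$ on an open set, hence everywhere.

The image $\Gamma'$ of $\pi_1(Z)$ has finite index in $\Gamma$. For $g\in\Gamma'$ there is $\phi_g\in\Lambda_1$ with $\cT\circ g=\phi_g\circ\cT$ at the period points. As $\phi_g$ is birational, this identity holds on $X$. So $\Gamma'$ preserves the foliation $\ker d\cT$, and by Zariski density so does $G$.

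An invariant foliation of $X$ corresponds to a subalgebra containing the parabolic stabilizer of a point. Its leaves are thus the fibers of a homogeneous fibration $X\to X'$, and they are connected and projective. The map $\cT$ descends to $X'$, so its polar divisors miss a general fiber. By Lemma \ref{lempole} their union is a hyperplane section. The fibers are therefore points, $\dim X=r$, and Proposition \ref{proptube} applies.

Finally, $Z$ also dominates $\Gb\backslash D$, so the image of $\lambda=\cT\circ\omega$ is dense in $D$ as well as in $D_1$. Two convex open sets with the same closure are equal.
\end{proof}

\subsection{Commensurability}

We shall apply Theorem \ref{thschwarz} to the {\em radial discs} $\tau=a+t\one$, with $a\in\R^r$ and $t\in\HH$. On such a disc the local monodromy at the origin is $e^N$. The limiting line is $e^{N(a)}\omega_\infty$, where $\cT=a$, so (B) holds. If $B\subsetneq\HH^r$ is closed analytic, then for a dense open set of $a$ the disc meets $B$ discretely. A holomorphic identity which holds on all these discs for large $\im t$ holds identically.

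\begin{theorem}\label{thcomm}
For an integral variation of Calabi-Yau type with a point of maximal unipotent monodromy, the following are equivalent:
\begin{enumerate}
\item the mirror map is commensurable;
\item $\Psi$ continues meromorphically to the unit polydisc;
\item there are no instanton corrections.
\end{enumerate}
\end{theorem}
\begin{proof}
Lemma \ref{lemcomm} and Proposition \ref{proptube} show that (1) and (3) are equivalent, and (3) clearly implies (2). Assume (2). Then $\Phi^e(\tau)=e^{N(\tau)}\Psi(q)$ is a horizontal meromorphic map $\HH^r\dashrightarrow\cF$. Its values are not yet known to be polarized Hodge structures. We prove this for a suitable factor.

{\em Step 1: splitting off the infinitesimal symmetries.} Let $S_0$ be a dense Zariski open subset of a connected finite \'etale cover of $S$, chosen so that the monodromy lies in $G$ and $\Phi$ is an immersion. Let $\mathfrak n\subset\g$ consist of the vector fields everywhere tangent to the immersed manifold $\Phi(\widetilde S_0)$. It is stable under monodromy, hence an ideal. Write $\g=\mathfrak n\oplus\mathfrak m$. Both ideals are real, since $\g_\R$ has an inner Cartan involution. Accordingly
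\[
\cF=\cF_1\times\cF_2,\qquad X=X_1\times X_2,\qquad V=V_1\otimes V_2 .
\]
If $\mathfrak m=0$, then $\dim X\le\dim\cF=r$ and we are done. Assume $\mathfrak m\neq0$.

The line of $\gamma_0$ is $\lim_{t\to\infty}e^{tN}\omega_\infty\in X$, so $\gamma_0=\gamma'\otimes\gamma''$. The submodules generated by $\gamma_0$ under $\mathfrak n$ and $\mathfrak m$ give real structures on $V_1$ and $V_2$. The two components of $H_s$ define polarized real variations on $V_1$ and $V_2$ over $\widetilde S_0$, of weights $d_1+d_2=d$ and with top Hodge numbers one. Here $d_2\ge1$ because $\dim V_2>1$. Since $N^d\ne0$, the $\mathfrak m$-component of $N$ has nonzero $d_2$th power, with image $\C\gamma''$. As $\gamma'\otimes W_2V_2\subset W_2V$, condition (B) passes from $V$ to $V_2$.

{\em Step 2: the second component of $\Phi^e$ is polarized outside a proper analytic subset.} Let $\mathcal P\to S_0$ be the flat principal $G$-bundle of the variation, a quotient of $G\times\widetilde S_0$. This bundle, its connection and the Hodge filtration are algebraic \cite{Del1}, \cite[(4.13)]{Sch}. In the adjoint bundle, consider the pairs $(s,\xi)$ such that the component of $\xi$ normal to $\Phi(\widetilde S_0)$ vanishes to order at least $k$ at $s$. These form a decreasing chain of Zariski closed sets. So we can fix $k$ for which this condition implies $\xi\in\mathfrak n$, at every $s$.

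Send $(g,s)$ to the $k$-jet of the immersed manifold $g\Phi(\widetilde S_0)$ at $g\Phi(s)$. This defines a $G$-equivariant morphism from $\mathcal P$ to the variety of $k$-jets of $r$-dimensional submanifolds of $\cF$. Like any morphism from a smooth variety, it is a $C^\infty$ fiber bundle over a dense Zariski open subset $J$ of the closure of its image. We may take $J$ to be $G$-stable. Since $\Phi^e=\Phi$ when all $\im\tau_j$ are large, there is a $\Z^r$-invariant closed analytic set $B\subsetneq\HH^r$ outside which $\Phi^e$ is a holomorphic immersion with jets in $J$.

Take a smooth path $\tau(u)$ in $\HH^r\setminus B$, starting where $\Phi^e=\Phi$. Lift its jets to a smooth path $(g(u),s(u))$ with $g(0)=1$. In local coordinates $(v,v')$ on $\cF$ in which $\Phi(\widetilde S_0)$ is $v'=0$, the image of $g(u)^{-1}\Phi^e$ is a graph $v'=\chi(u,v)$. The $v$-derivatives of $\chi$ of order at most $k$ vanish at the point $\Phi(s(u))$. Differentiating in $u$, we see that those of $\partial_u\chi$ of order less than $k$ vanish there too. So the normal component of $g(u)^{-1}g'(u)$ vanishes to order $k$, and $g(u)^{-1}g'(u)\in\mathfrak n$. Hence $g(u)$ acts trivially on $\cF_2$. Thus $\Phi^e(\tau(u))$ and $\Phi(s(u))$ have the same second component, as required.

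{\em Step 3.} On a general radial disc we now have a polarized variation on $V_2$, defined outside a discrete set and with trivial monodromy around its points. Theorem \ref{thschwarz} applies with $R=1$. It shows that the second component $\omega_2(\tau)\in X_2$ of the period point is that of $e^{N(\tau)}\omega_\infty$, which is polynomial in $\tau$. So $\dim X_2$ is the generic rank of $d\omega_2$. This rank is at most $r-\dim\cF_1$, because the tangent spaces of $\Phi(\widetilde S_0)$ contain those of $\cF_1$. Hence $\dim X\le r$, and Proposition \ref{proptube} gives (3).
\end{proof}

\subsection{Modularity}

\begin{theorem}\label{thmod}
Consider an integral variation of Calabi-Yau type of any weight $d\geq1$, over a base of any dimension $r\geq1$, with a point of maximal unipotent monodromy. The following are equivalent:
\begin{enumerate}
\item the mirror map is automorphic;
\item the mirror map continues to a meromorphic map from the unit polydisc to $\overline S$;
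\item there are no instanton corrections, and $\cH:S\to\Gb\backslash D$ is birational.
\end{enumerate}
In that case the mirror map identifies $\C(S)$ with the full field of automorphic functions for the arithmetic group $\Gb$.
\end{theorem}
\begin{proof}
Whenever $\cH$ is defined we have $\cH\circ z=\pi$, where $\pi:D\to\Gb\backslash D$ is the projection. So (3) gives $z=\cH^{-1}\circ\pi$, which implies (1) and the last assertion. As $\HH^r\subset D$, it also shows that $z$ is meromorphic where all $0<|q_j|<1$. Borel's extension theorem \cite{Bor}, applied after extracting roots of the $q_j$, extends $z$ meromorphically across the coordinate hyperplanes. This gives (2).

Next we show that (2) excludes instanton corrections. Outside a $\Z^r$-invariant closed analytic set $B_0\subsetneq\HH^r$, the map $z$ is holomorphic with values in $S$. Pull the variation back to $\HH^r\setminus B_0$. Continuing the identity $\cT(\omega(\tau))=\tau$ around a loop with monodromy $g$, we find that $\cT\circ g=\cT$ on a Zariski dense subset of $X$. By Lemma \ref{lempole}, $g\gamma_0=\pm\gamma_0$. Since $e^N$ also fixes $\gamma_0$, condition (A) holds on a general radial disc, with $R=1$. Theorem \ref{thschwarz} gives $\omega(\tau)=e^{N(\tau)}\omega_\infty$ on these discs, hence identically. By Proposition \ref{proptube} there are no instanton corrections.

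If (1) holds, Lemma \ref{lemcomm} gives the same conclusion, and $D_1=D\supset\HH^r$. Under either (1) or (2), then, $\cH$ is defined and $z$ is meromorphic on $\HH^r$. It remains to show that $\deg\cH=1$.

Choose a smooth dense Zariski open set $M\subset\Gb\backslash D$ over which $\cH$ is finite \'etale and above which $\Gb$ acts freely. Put $B=D\setminus\pi^{-1}(M)$ and
\[
D^\sharp=\{(s,\tau)\in S\times(D\setminus B):\cH(s)=\pi(\tau)\}.
\]
This is a $\Gb$-equivariant covering of $D\setminus B$ of degree $\deg\cH$. It is also the principal $\Gb$-covering of $\cH^{-1}(M)$ defined by the monodromy. It is connected, because $\pi_1(\cH^{-1}(M))\to\pi_1(S)\to\Gb$ is surjective.

Over $\HH^r\setminus B$ the graph of $z$ is irreducible and shares an open subset with $D^\sharp$. It is therefore a connected component of the restricted covering, of degree one, and so gives a section. Proposition \ref{propcover} shows that $\deg\cH=1$.
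\end{proof}

\section{Applications}\label{secapp}

With one parameter, Theorem \ref{thmod} takes the form of Picard-Fuchs uniformization. As in \cite{Dor1}, an orbifold uniformizing equation is a second order equation whose ratio of solutions is the developing map to $\HH$ of an orbifold structure on $\overline S$.

\begin{corollary}
Let $r=1$, with $d$ arbitrary. The mirror map is automorphic if and only if it is meromorphic on $|q|<1$. This holds if and only if the Picard-Fuchs equation is projectively equivalent to the $d$th symmetric power of an orbifold uniformizing equation. If $\overline S=\PP^1$, the mirror map is then a Hauptmodul for an arithmetic group.
\end{corollary}
\begin{proof}
Under condition (3) of Theorem \ref{thmod}, the periods span, up to a common factor, the same space as $1,\tau,\dots,\tau^d$, and $\tau$ is the developing map of $\overline S=\Gb\backslash\HH^*$. Conversely, let the equation be such a symmetric power. Then $P$ is a cusp, and we may normalize the developing map $\sigma$ to have monodromy $\sigma\mapsto\sigma+1$ there. Thus $\tau=\sigma+c$ for a constant $c$, and Definition \ref{defaut} is satisfied.
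\end{proof}

\begin{example}
For $M_n$-polarized K3 surfaces $X$ is a conic, so there are no instanton corrections. Doran's invariant $\cH_n$ is $\cH$ followed by $\Gb\backslash\HH\to\Gamma_0(n)^*\backslash\HH$. Thus $\cH$ is birational exactly when $\cH_n$ is an orbifold covering. This means that away from the cusps each ramification index of $\cH_n$ divides the orbifold order of the image point, which is the criterion of \cite{Dor1}.
\end{example}

The modular mirror maps also solve an extremal problem. For $r=1$, let $\varpi_0$ be the period over $\gamma_0$ of a nonzero rational section of $F^d$.

\begin{corollary}
Let $r=1$. Let $\varphi$ be a holomorphic map from the unit disc to $\overline S$ with $\varphi(0)=P$, such that $\varpi_0\circ\varphi$ continues meromorphically to the disc. Then $|(q\circ\varphi)'(0)|\le1$. If equality holds, the mirror map is automorphic and $\varphi$ is its composition with a rotation.
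\end{corollary}
\begin{proof}
We may assume $\alpha=(q\circ\varphi)'(0)\ne0$. Pull the variation back by $w\mapsto\varphi(w/\alpha)$, for $|w|<|\alpha|$. Since the period points span $V$, the hypothesis says that the monodromy fixes $\gamma_0$. The limiting line is $\omega_\infty$. Theorem \ref{thschwarz} gives $|\alpha|\le1$, and in the case of equality $q(\varphi(w/\alpha))=w$. Now apply Theorem \ref{thmod}.
\end{proof}

When $\overline S=\PP^1$, $\varpi_0\in\Z[[z]]$ and $q=z+O(z^2)$, the inequality also follows from Andr\'e's algebraicity criterion \cite[Ch.~VIII]{And2}; see \cite{CDT}. The proof above needs no integrality and determines the case of equality.

We end with threefolds, for any number of parameters.

\begin{corollary}
In Example \ref{egthree}, suppose that some instanton number is nonzero. Then the mirror map is neither commensurable nor meromorphic on the unit polydisc, and
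\[
\limsup_{|\beta|\to\infty}|n_\beta|^{1/|\beta|}>1,\qquad\text{where } |\beta|=\beta_1+\dots+\beta_r .
\]
\end{corollary}
\begin{proof}
The first assertion follows from Theorems \ref{thcomm} and \ref{thmod}. If the upper limit were at most $1$, then $I$, and hence $\Psi$, would be holomorphic on the unit polydisc. Theorem \ref{thcomm} would give $I=0$.
\end{proof}

\begin{remark}
These results decide when a mirror map is automorphic. They do not decide which of the resulting Hauptmoduln are Thompson series for the Monster, which is the further content of the conjecture in \cite{LY}.
\end{remark}

\end{document}
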